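\documentclass[a4paper,12pt,centertags]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathrsfs,amssymb,mathtools}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\e}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\scalar}[1]{\langle #1\rangle}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\cov}{\mathcal{S}}
\newcommand{\dom}{\mathcal{O}}

\begin{document}
\title[Smoothness of the densities]{Smoothness of the densities for the three dimensional Navier--Stokes equations with noise}
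\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that finite dimensional projections of weak solutions of the three dimensional Navier--Stokes equations with additive noise have, at every positive time, a $C^\infty$ density with rapidly decreasing derivatives. The result holds on the torus and in bounded domains, for every limit of Leray's regularization, and the noise needs to be non--degenerate only in an arbitrarily small open set. The densities are also Lipschitz in time in each seminorm of the Schwartz space. No regularity or uniqueness of the solutions is assumed.
\end{abstract}
\maketitle

\section{Introduction}

A weak solution of a randomly forced equation may have a smooth distribution even if its trajectories are not smooth. We study this possibility for the Navier--Stokes equations
\begin{equation}\label{e:nse}
  \begin{cases}
    \dot u+(u\cdot\nabla)u+\nabla p=\nu\Delta u+\dot\eta,\\
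    \Div u=0,
  \end{cases}
\end{equation}
where $\nu>0$ and $\dot\eta$ is a Gaussian force, white in time. The fluid occupies a region $\dom$, which is either the three dimensional torus (velocities then have zero mean) or a smooth, bounded, connected domain of $\R^3$ with the no--slip condition. The objects of interest are the laws of the projections $\pi_Fu(t)$ onto finite dimensional spaces $F$.

In dimension two these laws have smooth densities, by a theorem of Mattingly and Pardoux \cite{MatPar} that allows very degenerate noise. In dimension three, Debussche and Romito \cite{DebRom}, building on an idea of Fournier and Printems \cite{FouPri}, proved that densities exist and belong to the Besov spaces $B^s_{1,\infty}$ for $s<1$, with a finite improvement for stationary solutions. Romito then obtained H\"older continuity in time with any exponent below $\frac12$ \cite{RomTime} and H\"older continuity in space \cite{RomHolder}, and extended the existence of densities beyond limits of Galerkin approximations \cite{RomUncond}. The method is surveyed in \cite{RomSimple}. As far as we know, smoothness of the densities has remained open in dimension three. The obstruction, pointed out in \cite{DebRom}, is that Malliavin calculus calls for estimates on the linearized equation, and these are out of reach near a singularity.

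Here we prove that the densities belong to the Schwartz space (Theorem~\ref{t:main1}) and are Lipschitz in time with values in that space (Theorem~\ref{t:main2}). This holds at every positive time, whether or not the solution is singular then, and for every solution obtained as a limit of Leray's regularization \cite{Ler}, stationary ones included. The force may be confined to an arbitrarily small ball.

The idea is to vary the noise in a way that the singularities do not feel. By partial regularity, at any given time the velocity is bounded in most small balls, with polynomial bounds. In one such ball we build a perturbation $\rho$, compactly supported in space and time, such that $u+\rho$ solves the equations with an additional smooth force, also compactly supported. Outside the ball the velocity does not change, so no stability estimate is needed there. The perturbation does move $\pi_Fu(t)$, and by Girsanov's theorem the additional force only multiplies the probability by a weight. An integration by parts in the amplitude of $\rho$ gives the rapid decay of the characteristic function. The delicate point is to make the additional force smooth while $u$ is only known to be bounded. We do this by an iteration of parametrices on shrinking scales.

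Several ingredients are classical. Partial regularity is due to Scheffer \cite{Sch} and to Caffarelli, Kohn and Nirenberg \cite{CKN}, whose induction on scales we follow in Lemma~\ref{l:eps}. Its stochastic version is in \cite{FlaRom02}, and estimates uniform along Leray's regularization appear in \cite{ChoVas}. Integration by parts through Girsanov's theorem goes back to Bismut \cite{Bis}. Balancing a small error against a large bound on derivatives is the principle behind \cite{FouPri,DebRom,BalCar}. Forces localized in space have been studied in connection with mixing, see \cite{Shi,LiuXiaZha}.

Our setting differs from that of \cite{DebRom,RomTime} in two respects. We approximate by mollification and not by spectral truncation, and our noise is infinite dimensional. See Remark~\ref{r:scope}.

\section{Main results}

\subsection{Notations}

The letter $c$ stands for a positive constant that may change from line to line. Unless a subscript says otherwise, it does not depend on the parameters $\delta$, $r$, $a$ and $\xi$ introduced below. The ball with centre $x$ and radius $r$ is $B(x,r)$. For vector fields $b,u$ we put $\Div(b\otimes u)=\sum_i\partial_i(b_iu)$, which equals $(b\cdot\nabla)u$ when $\Div b=0$.

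\subsubsection{Function spaces}

On a Euclidean space, the Schwartz space $\mathscr S$ consists of the smooth functions for which all the norms
\[
  \|f\|_{(k)}=\max_{|\beta|\le k}\,\sup_y\,(1+|y|)^k|\partial^\beta f(y)|
\]
are finite. It embeds continuously in $L^1$ and in every Besov space.

\subsubsection{Navier--Stokes framework}

As usual \cite{Tem}, $H$ and $V$ are the closures in $L^2$ and $H^1$ of the smooth solenoidal fields, with compact support in $\dom$ or, on the torus, with zero mean. We write $\scalar{\cdot,\cdot}$ for the product of $H$, and $\|x\|_V=\|\nabla x\|_{L^2}$. The orthogonal projection of $L^2$ onto $H$ is $\Pi$, the Stokes operator is $A=-\Pi\Delta$, and $\pi_F$ is the orthogonal projection onto a subspace $F$ of $H$.

The noise is $\dot\eta=\cov\dot W$, where $W$ is a cylindrical Wiener process on a separable Hilbert space $K$ and $\cov:K\to H$ is a Hilbert--Schmidt operator.

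\subsection{Leray approximations}

Fix a smooth probability density supported in $B(0,1)$, and let $J=J_\delta$ be the convolution with its rescaling to $B(0,\delta)$. In a bounded domain, fields are first extended by zero. Then $\Div Jx=0$ for $x\in H$, and
\begin{equation}\label{e:J}
  \|Jx\|_{L^q}\le\|x\|_{L^q},\qquad
  \|Jx\|_{L^\infty}\le c\,\delta^{-3/2}\|x\|_{L^2}.
\end{equation}
Leray's regularization of \eqref{e:nse} is
\begin{equation}\label{e:leray}
  du^\delta+\bigl(\nu Au^\delta+\Pi\Div(J_\delta u^\delta\otimes u^\delta)\bigr)\,dt=\cov\,dW.
\end{equation}
We take initial conditions independent of $W$ and such that $\sup_\delta\E\|u^\delta(0)\|_H^q<\infty$ for every $q$. This covers a fixed initial condition $x\in H$, as well as stationary solutions of \eqref{e:leray}.

The following facts are standard, and are proved as in \cite{FlaGat,Fla}. Equation \eqref{e:leray} has a pathwise unique strong solution, with paths in $C([0,T];H)\cap L^2(0,T;V)$, and for all $q$ and $T$
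\begin{equation}\label{e:energy}
  \sup_\delta\E\Bigl[\Bigl(\sup_{[0,T]}\|u^\delta\|_H^2+\int_0^T\|u^\delta\|_V^2\,dt\Bigr)^q\Bigr]<\infty.
\end{equation}
The laws of $u^\delta$ are tight in $L^2_{\rm loc}([0,\infty);H)\cap C([0,\infty);D(A)')$, and each limit point as $\delta\to0$ is a weak martingale solution of \eqref{e:nse}. We call such a solution a \emph{Leray limit}. By \eqref{e:energy}, along the corresponding subsequence any finite family of variables $\scalar{u^\delta(t_j),\xi_j}$, with $\xi_j\in H$, converges in law with all moments.

\subsection{Assumptions on the covariance}

We ask slightly more than a finite trace: for some orthonormal basis $(q_k)$ of $K$,
\begin{equation}\label{e:hpreg}
  \sum_k\|\cov q_k\|_{L^6}^2<\infty.
\end{equation}
The non--degeneracy condition is local. We assume that there are a non--empty open set $D\subset\dom$ and an integer $m\geq1$ such that
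\begin{equation}\label{e:hpnd}
  \Pi f\in\cov(K)\qquad\text{for every }f\in H^m_0(D;\R^3).
\end{equation}
Let $\cov^+\Pi f$ be the solution of least norm of $\cov h=\Pi f$. By the closed graph theorem, $\cov^+\Pi$ is bounded from $H_0^m(D;\R^3)$ to $K$.

Finally, we consider finite dimensional spaces $F\subset V$ such that
\begin{equation}\label{e:hpF}
  \xi\in F\ \text{ and }\ \curl\xi=0\text{ in }D\quad\Longrightarrow\quad\xi=0.
\end{equation}
Since $\|\curl\xi\|_{L^2}=\|\xi\|_V$, this is automatic if $D=\dom$. It holds for \emph{every} $D$ if $F$ is spanned by eigenvectors of $A$. Indeed, the curl of an eigenvector solves a Helmholtz equation, hence is real analytic in $\dom$.

\begin{remark}
Here are two examples in which \eqref{e:hpreg} and \eqref{e:hpnd} hold.
\begin{enumerate}
\item On the torus, take $K=H$, $D=\dom$ and $\cov=A^{-\gamma/2}$ with $\gamma>\frac32$. These are all the powers of $A$ that give a trace class covariance, and they include the model noises of \cite{DapDeb,FlaRom08}.
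\item In either geometry, let $D$ be a small ball and let $\chi\in C_c^\infty(\dom)$ equal $1$ on $D$. Take $K=H^m(\dom;\R^3)$ with $m\ge3$, and $\cov h=\Pi(\chi h)$. This is a random body force acting only on the support of $\chi$.
\end{enumerate}
\end{remark}

\subsection{Smoothness of the density}

Assumptions \eqref{e:hpreg} and \eqref{e:hpnd} are in force from now on.

\begin{theorem}\label{t:main1}
Let $u$ be a Leray limit and let $F$ be a finite dimensional subspace of $V$ satisfying \eqref{e:hpF}. For all times $0<t_1<\dots<t_n$, the random variable
\[
  \bigl(\pi_Fu(t_1),\dots,\pi_Fu(t_n)\bigr)
\]
has a density with respect to the Lebesgue measure on $F^n$, and this density belongs to $\mathscr S(F^n)$.
\end{theorem}

The same estimate controls the increments in time.

\begin{theorem}\label{t:main2}
Let $u$ be a Leray limit, let $F$ be spanned by finitely many eigenvectors of $A$, and let $f(t)$ be the density of $\pi_Fu(t)$. For every $k\ge0$ and $0<t_0<T$ there is $c>0$ such that
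\[
  \|f(t)-f(s)\|_{(k)}\le c\,|t-s|,\qquad s,t\in[t_0,T].
\]
In particular $f$ is locally Lipschitz on $(0,\infty)$ with values in $L^1(F)$, and in $B^\beta_{1,\infty}(F)$ for every $\beta>0$.
\end{theorem}

Both theorems follow from Proposition~\ref{p:fourier}, a bound on characteristic functions. Its two ingredients are prepared in Sections~\ref{s:ball} and~\ref{s:perturbation}. In those sections we fix $0<t_0<T$, and for $t_*\in[t_0,T]$ and small $r>0$ we write
\[
  I=\bigl[t_*-\tfrac12r^2,\ t_*+\tfrac12r^2\bigr].
\]
No constant depends on $t_*$.

\section{The estimate in a small ball}\label{s:ball}

We show that, among many small balls, there is with overwhelming probability one in which the velocity is bounded, uniformly in $\delta$.

\begin{proposition}\label{p:ball}
Given $c_0>0$ and $k\ge1$, there are $r_0,c>0$ with the following property. Let $r\le r_0$ and $\delta\le r/4$. Let $B(x_l,3r)$, $l=1,\dots,L$, be disjoint balls in $\dom$, with $L\ge c_0r^{-3}$. Then, with probability at least $1-cr^k$, there is $l$ such that
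\[
  |u^\delta|\le 2/r\qquad\text{a.e. in }I\times B(x_l,r).
\]
\end{proposition}

Until the end of the section we write $u$ for $u^\delta$.

\subsection{Global bounds}

Set
\[
  z(t)=\int_0^t\e^{-\nu(t-s)A}\cov\,dW_s,\qquad v=u-z,\qquad b=Ju.
\]
Then $\Div v=\Div b=0$ and, for a pressure $p$ with zero mean,
\begin{equation}\label{e:v}
  \partial_tv-\nu\Delta v+\Div(b\otimes u)+\nabla p=0.
\end{equation}

\begin{lemma}\label{l:global}
Let $\Sigma=(t_0/2,T+1)\times\dom$. All moments of
\[
  Z=\|z\|_{L^\infty(\Sigma)}+\int_\Sigma\bigl(|v|^3+|p|^{3/2}\bigr)
\]
are bounded uniformly in $\delta$. Moreover, for each $\delta$, almost surely $u\in L^6(\Sigma)$ and $\partial_tv,\nabla^2v,\nabla p\in L^2(\Sigma)$.
\end{lemma}

\begin{proof}
The Stokes semigroup is analytic on solenoidal fields in $L^6$ \cite{Gig}, so that $\|\e^{-tA}x\|_{L^\infty}\le ct^{-1/4}\|x\|_{L^6}$ for bounded $t$. By the factorization formula \cite{DapZab},
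\[
  z(t)=c\int_0^t(t-s)^{-\frac58}\e^{-\nu(t-s)A}Y_s\,ds,\qquad
  Y_s=\int_0^s(s-\sigma)^{-\frac38}\e^{-\nu(s-\sigma)A}\cov\,dW_\sigma .
\]
By \eqref{e:hpreg} the Gaussian variables $Y_s$ have all moments in $L^6$, uniformly in $s\le T+1$. As $\frac58+\frac14<1$, H\"older's inequality gives all moments of $\|z\|_{L^\infty(\Sigma)}$. The bound on $v$ in $L^3$ now follows from \eqref{e:energy} and interpolation.

For the pressure we argue as in \cite{SohWah}. We use the maximal regularity of the Stokes system \cite{GigSoh}: for $1<s,q<\infty$ and zero initial value, the norms of $\partial_tv$, $\nabla^2v$ and $\nabla p$ in $L^s_tL^q_x$ are controlled by that of the force. We apply it to $v$ multiplied by a smooth function of time, null near $0$ and equal to $1$ after $t_0/2$. By \eqref{e:J},
\[
  \|(b\cdot\nabla)u\|_{L^{3/2}_tL^{9/8}_x}\le\|u\|_{L^6_tL^{18/7}_x}\|\nabla u\|_{L^2_tL^2_x},
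\]
and the right--hand side is controlled by \eqref{e:energy}. Since $W^{1,9/8}\subset L^{3/2}$, the bound on $p$ follows. For fixed $\delta$ the field $b$ is bounded, so we may also take $s=q=2$. This gives the last claim, because then $v\in L^\infty(t_0/2,T+1;V)$.
\end{proof}

\subsection{An \texorpdfstring{$\epsilon$}{epsilon}--regularity lemma}

Let $Q(t,x;r)=(t-r^2,t)\times B(x,r)$. The next lemma is deterministic. We include its proof because it has to be uniform in the mollification.

\begin{lemma}\label{l:eps}
There is $\epsilon_*>0$, depending only on $\nu$ and on the mollifier, such that if $Q=Q(t,x;3r)\subset\Sigma$, $\delta\le r/4$ and
\[
  r^{-2}\int_Q\bigl(|v|^3+|p|^{3/2}\bigr)+r\|z\|_{L^\infty(Q)}\le\epsilon_*,
\]
then $|v|\le1/r$ a.e. in $Q(t,x;r)$.
\end{lemma}

\begin{proof}
The Navier--Stokes scaling, which turns $\delta$ into $\delta/r$, reduces the claim to $r=1$ and $\delta\le\frac14$. Take any point of $Q(t,x;1)$ as the origin. Then
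\[
  \|v\|_{L^3}+\|p\|_{L^{3/2}}+\|z\|_{L^\infty}\le\epsilon\qquad\text{on }Q(0,0;2),
\]
where $\epsilon\le1$ is as small as we wish if $\epsilon_*$ is small. Put $r_k=2^{-k}$, $B_k=B(0,r_k)$, $Q_k=Q(0,0;r_k)$ and
\[
  a_k=r_k^{-3}\Bigl(\sup_{-r_k^2\le t\le0}\int_{B_k}|v(t)|^2+\int_{Q_k}|\nabla v|^2\Bigr).
\]
Note that $a_{k+1}\le8a_k$. We shall prove that $a_k\le1$ for all $k$. The lemma then follows from Lebesgue's differentiation theorem.

Let $\phi\ge0$ be smooth and vanish near the parabolic boundary of $Q(0,0;\frac32)$. Multiply \eqref{e:v} by $2\phi v$, write $u=v+z$, and use Young's inequality on the term $2\phi z\cdot(b\cdot\nabla)v$. For $t\le0$ we get
\begin{multline}\label{e:lei}
  \int\phi|v(t)|^2+\nu\int^t\!\!\int\phi|\nabla v|^2
  \le\iint|v|^2\,|\partial_t\phi+\nu\Delta\phi|+2\int^t\!\!\int p\,v\cdot\nabla\phi\\
  +\iint\Bigl(|b||v|\bigl(|v|+2|z|\bigr)|\nabla\phi|+\nu^{-1}\phi|z|^2|b|^2\Bigr).
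\end{multline}
The norm of $b$ in $L^3(Q(0,0;\frac32))$ is at most $c\epsilon$. A fixed cut--off $\phi$ therefore gives $a_0\le c\epsilon^2$, and so $a_k\le c\epsilon^2$ for $k\le3$.

Let now $n\ge4$, and assume that $a_k\le\mu^2$ for all $k<n$, where $\epsilon\le\mu\le1$. Then $a_n\le8\mu^2$. We claim that, for $1\le k\le n$ and $2\le q\le6$,
\begin{equation}\label{e:scales}
  \begin{gathered}
  \|u\|_{L^\infty_tL^2_x(Q_k)}+\|b\|_{L^\infty_tL^2_x(Q_k)}\le c\mu r_k^{3/2},\\
  \|v\|_{L^2_tL^q_x(Q_k)}+\|z\|_{L^2_tL^q_x(Q_k)}\le c\mu r_k^{1+3/q}.
  \end{gathered}
\end{equation}
The second line is Sobolev's inequality, and the bound on $u$ is clear. If $\delta\le r_k$, then $\|b\|_{L^2(B_k)}\le\|u\|_{L^2(B_{k-1})}$. If $\delta>r_k$, choose $j$ with $2\delta\le r_j<4\delta$. Then $1\le j<k$, and $|b|\le c\delta^{-3/2}\|u\|_{L^2(B_j)}\le c\mu$ on $Q_k$. This proves \eqref{e:scales}.

Write $p=p_1+p_2$, where $p_1=\sum_{i,j}R_iR_j(\uno_{B_1}b_iu_j)$ and $R_i$ are the Riesz transforms on $\R^3$. By \eqref{e:v}, $p_2$ is harmonic in $B_1$. Interior estimates and the Calder\'on--Zygmund inequality give
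\begin{equation}\label{e:p2}
  \int_{-1}^0\|\nabla p_2(t)\|_{L^\infty(B_2)}\,dt\le c\epsilon .
\end{equation}
Let $2\le k\le n$. By \eqref{e:scales}, the contribution of $B_{k-1}$ to $p_1$ has norm at most $c\mu^2r_k^3$ in $L^2_tL^{3/2}_x(Q_k)$. Each annulus $B_j\setminus B_{j+1}$, $1\le j\le k-2$, contributes at most $c\mu^2$ pointwise on $Q_k$. Using \eqref{e:scales} again, with $q=2,3,4$,
\begin{equation}\label{e:cubic}
  \int_{Q_k}\Bigl(|p_1||v|+|b||v|\bigl(|v|+|z|\bigr)+|z|^2|b|^2\Bigr)\le c\,k\,\mu^3r_k^5 .
\end{equation}

Let $\Gamma$ be the kernel of $\partial_t-\nu\Delta$. Take $\phi=\chi\,\Gamma(r_n^2-t,x)$, where $0\le\chi\le1$ is a fixed cut--off, equal to $1$ on $Q_3$ and, for $t\le0$, null outside $\overline{Q_2}$. Then $|\partial_t\phi+\nu\Delta\phi|\le c$, $\int\phi\,dx\le1$, and $\phi\ge cr_n^{-3}$ on $Q_n$. Moreover $\phi+|\nabla\phi|\le cr_k^{-4}$ on $Q_k\setminus Q_{k+1}$ for $2\le k<n$, and on $Q_n$ for $k=n$.

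Let $Y$ be the supremum over $t\le0$ of the left--hand side of \eqref{e:lei}. Since $\int p_2v\cdot\nabla\phi=-\int\phi v\cdot\nabla p_2$, the estimates \eqref{e:p2} and \eqref{e:cubic} yield
\[
  Y\le c\epsilon^2+c\epsilon Y^{1/2}+c\mu^3\sum_{k\ge2}k\,r_k .
\]
Hence $a_n\le c_1(\epsilon^2+\mu^3)$, with $c_1$ independent of $n$ and $\mu$. We may take $c_1\ge1$ so large that $a_k\le c_1\epsilon^2$ for $k\le3$. Choose $\mu^2=2c_1\epsilon^2$, and then $\epsilon$ so small that $2c_1\mu\le1$. Then $a_n\le\mu^2$, and the induction closes.
\end{proof}

\subsection{Proof of Proposition~\ref{p:ball}}

By Lemma~\ref{l:global}, the event $\{Z\le r^{-1/2}\}$ has probability at least $1-cr^k$. For small $r$ the cylinders $Q(t_*+\frac12r^2,x_l;3r)$ are disjoint subsets of $\Sigma$. On that event, the integral of $|v|^3+|p|^{3/2}$ over one of them is at most $Z/L\le cr^{5/2}$, and $r\|z\|_{L^\infty(\Sigma)}\le r^{1/2}$. If $r$ is small, Lemma~\ref{l:eps} applies to this cylinder, and so $|u|\le|v|+|z|\le2/r$ a.e. in $I\times B(x_l,r)$.\qed

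\section{The local perturbation}\label{s:perturbation}

This section is deterministic and takes place in $\R\times\R^3$. Fix an even function $\varphi\in C_c^\infty(B(0,\frac14))$ with integral one, and $\vartheta\in C_c^\infty(-\frac14,\frac14)$ with $\vartheta(0)=1$. Given a ball $B=B(x_0,r)$ and a unit vector $e\in\R^3$, set
\begin{equation}\label{e:w}
  \alpha=r^{32(m+1)},\qquad
  w(t,x)=\alpha r\,\vartheta\Bigl(\frac{t-t_*}{r^2}\Bigr)\curl\Bigl(\varphi\Bigl(\frac{x-x_0}{r}\Bigr)e\Bigr).
\end{equation}
Then $\|w\|_{L^\infty}\le c\alpha$. We correct $aw$ so that it can be added to a given velocity $U$ at the price of a smooth force.

\begin{proposition}\label{p:pert}
Let $r$ be small enough and $\delta\le\delta_0(r)$. Let $U$ be a real vector field, null outside $I\times B$, with $\|U\|_{L^6}\le5r^{-1/6}$. There are vector fields $\rho^a,f^a$ and a tensor field $g^a$, which are polynomials in $a\in\C$ with real coefficients, with the following properties.
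\begin{enumerate}
\item They are supported in a compact subset of $(\operatorname{int}I)\times\overline{B(x_0,\frac34r)}$. They are measurable functions of $U$, and their values up to time $t$ depend only on the values of $U$ up to time $t$.
\item The field $\rho=\rho^a$ is continuous, it is the curl of a compactly supported field, it belongs to $L^2_tH^1_x$, and for some $\varpi\in L^2$
\begin{equation}\label{e:rho}
  \partial_t\rho-\nu\Delta\rho+\Div\bigl(J(U+\rho)\otimes(U+\rho)-JU\otimes U\bigr)+\nabla\varpi=f^a+\Div g^a .
\end{equation}
\item For $|a|\le2$,
\[
  \|\rho^a-aw\|_{L^\infty}\le c\alpha r^5,\qquad
  \|f^a\|_{L^2_tH^m_x}\le cr,\qquad
  \|g^a\|_{L^6}\le\exp(-\delta^{-15/8}).
\]
\end{enumerate}
\end{proposition}

The remainder $g^a$ is due only to the mollifier. It is small enough to beat the instability of \eqref{e:leray}, see Lemma~\ref{l:compare}.

\subsection{A parametrix with small support}

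\begin{lemma}\label{l:parametrix}
For $0<\eta\le1$ there are convolution operators $\mathcal G_\eta$, $\mathcal R_\eta$ from tensor fields to vector fields, with real kernels supported in $[0,\eta^2]\times\overline{B(0,\eta)}$, such that the following holds. For every compactly supported $g\in L^6$, the field $\mathcal G_\eta g$ is continuous, it is the curl of a compactly supported field, and
\begin{gather}
  (\partial_t-\nu\Delta)\mathcal G_\eta g+\nabla\varpi=\Div g-\mathcal R_\eta g\qquad\text{for some }\varpi\in L^2,\label{e:par1}\\
  \|\mathcal G_\eta g\|_{L^\infty}\le c\eta^{1/6}\|g\|_{L^6},\qquad
  \|\mathcal R_\eta g\|_{L^2_tH^m_x}\le c\eta^{-m-1}\|g\|_{L^2}.\label{e:par2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Theta(t,x)=\nu\int_t^\infty\Gamma(s,x)\,ds$ for $t>0$, and $\Theta=0$ for $t<0$. With $\delta_0$ the Dirac mass,
\[
  (\partial_t-\nu\Delta)\Theta=\frac{\delta_0(t)}{4\pi|x|},\qquad
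  |\partial_x^\beta\Theta|\le c_\beta\bigl(|x|+\sqrt t\bigr)^{-1-|\beta|}.
\]
Let $\zeta\in C_c^\infty((-1,1)\times B(0,1))$ equal $1$ near the origin. Set $E=\zeta\Theta$ and $P(x)=\zeta(0,x)/(4\pi|x|)$. Then
\[
  (\partial_t-\nu\Delta)E=\delta_0(t)P+R',\qquad-\Delta P=\delta_0(x)-R''.
\]
Here $R''\in C_c^\infty(B(0,1))$, while $R'=(\partial_t\zeta-\nu\Delta\zeta)\Theta-2\nu\nabla\zeta\cdot\nabla\Theta$ vanishes near the origin, so all its space derivatives are bounded. Rescale by
\[
  E_\eta=\tfrac1\eta E\bigl(\tfrac t{\eta^2},\tfrac x\eta\bigr),\quad
  P_\eta=\tfrac1\eta P\bigl(\tfrac x\eta\bigr),\quad
  R'_\eta=\tfrac1{\eta^3}R'\bigl(\tfrac t{\eta^2},\tfrac x\eta\bigr),\quad
  R''_\eta=\tfrac1{\eta^3}R''\bigl(\tfrac x\eta\bigr).
\]
Writing $*$ for convolution in space and time, and $*_x$ for convolution in space, define
\[
  \mathcal G_\eta g=\curl\curl\Div(E_\eta*g),\qquad
  \mathcal R_\eta g=\Div\bigl(R''_\eta*_xg+\Delta R'_\eta*g\bigr).
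\]
Let $Y=\Div(P_\eta*_xg+R'_\eta*g)$. Then
\[
  (\partial_t-\nu\Delta)\mathcal G_\eta g=\curl\curl Y=-\Delta Y+\nabla\Div Y,
\]
and $-\Delta Y=\Div g-\mathcal R_\eta g$. This is \eqref{e:par1} with $\varpi=-\Div Y$.

The third space derivatives of $E_\eta$ are bounded by $c(|x|+\sqrt t)^{-4}$ on their support, so their norm in $L^{6/5}$ is at most $c\eta^{1/6}$. This gives the continuity of $\mathcal G_\eta g$ and the first bound in \eqref{e:par2}. The space derivatives of order $j$ of $R''_\eta$ and of $\Delta R'_\eta$ have norm at most $c_j\eta^{-j}$, in $L^1(\R^3)$ and $L^1(\R^4)$ respectively. This gives the second bound.
\end{proof}

\subsection{Proof of Proposition~\ref{p:pert}}

Let $\eta_j=2^{-j}r^{31}$ and $M=\lfloor r/(4\delta)\rfloor-1$. Starting from $\rho_0=aw$, and writing $U_{-1}=U$ and $U_j=U+\rho_0+\dots+\rho_j$, define
\begin{align*}
  g_j&=JU_j\otimes U_j-JU_{j-1}\otimes U_{j-1}=J\rho_j\otimes U_j+JU_{j-1}\otimes\rho_j,
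    &&0\le j\le M,\\
  \rho_{j+1}&=-\mathcal G_{\eta_j}g_j,&&0\le j<M.
\end{align*}
Then set
\[
  \rho^a=\sum_{j=0}^M\rho_j,\qquad
  f^a=a(\partial_t-\nu\Delta)w+\sum_{j=0}^{M-1}\mathcal R_{\eta_j}g_j,\qquad
  g^a=g_M .
\]
These are polynomials in $a$. They depend on $U$ in a non--anticipating way, because the kernels vanish for negative times.

The passage from $\rho_j$ to $g_j$ enlarges the support by $\delta$ in space. The passage from $g_j$ to $\rho_{j+1}$ or to $\mathcal R_{\eta_j}g_j$ enlarges it by $\eta_j$ in space and by $\eta_j^2$ in time. For small $r$ we have
\[
  \tfrac14r+(M+1)\delta+\sum_j\eta_j\le\tfrac34r,\qquad
  \tfrac14r^2+\sum_j\eta_j^2<\tfrac12r^2,
\]
which proves (1).

The sum of the $g_j$ telescopes to $J(U+\rho)\otimes(U+\rho)-JU\otimes U$, so \eqref{e:rho} follows by summing \eqref{e:par1}. In particular $\rho$ is a compactly supported solution of the Stokes system with force in $L^2_tH^{-1}_x$, hence it belongs to $L^2_tH^1_x$. This proves (2).

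Let $|a|\le2$. As long as $\sum_{i\le j}\|\rho_i\|_{L^\infty}\le1$, the norms of $U_{j-1}$ and $U_j$ in $L^6$ are at most $6r^{-1/6}$. By \eqref{e:J} and \eqref{e:par2},
\[
  \|g_j\|_{L^6}\le cr^{-1/6}\|\rho_j\|_{L^\infty},\qquad
  \|\rho_{j+1}\|_{L^\infty}\le cr^5\,2^{-j/6}\|\rho_j\|_{L^\infty}.
\]
Take $r$ so small that $cr^5\le\frac12$ and $2\|\rho_0\|_{L^\infty}\le1$. By induction these bounds hold for all $j$. Therefore $\|\rho^a-aw\|_{L^\infty}\le c\alpha r^5$ and
\begin{equation}\label{e:gj}
  \|g_j\|_{L^2}\le\|g_j\|_{L^6}\le c\alpha r^{-1}\,2^{-j(j-1)/12}.
\end{equation}
This decay is faster than any power of $\eta_j$. Hence, by \eqref{e:par2},
\[
  \|f^a\|_{L^2_tH^m_x}\le c\alpha r^{-m-2}+c\alpha r^{-31(m+1)-1}\sum_{j\ge0}2^{j(m+1)-j(j-1)/12}\le cr^m\le cr .
\]
Finally, for fixed $r$ the number $M$ is of order $1/\delta$. Thus \eqref{e:gj} gives $\|g_M\|_{L^6}\le\exp(-c_r\delta^{-2})$ for small $\delta$, and (3) follows.\qed

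\section{The estimate of the characteristic function}

Fix a space $F$ satisfying \eqref{e:hpF} and times $t_0\le t_1<\dots<t_n\le T$. For a path $y$ with values in $H$ and for $\xi=(\xi_1,\dots,\xi_n)\in F^n$, write
\[
  X_\xi(y)=\sum_{j=1}^n\scalar{y(t_j),\xi_j}.
\]
Let $\mathcal P_q$ be the set of functionals $\Upsilon(y)=\sum_{j\le q}\Upsilon_j(\bar y,\dots,\bar y)$, where $\bar y=(y(t_1),\dots,y(t_n))$ and each $\Upsilon_j$ is a complex valued $j$--linear form on $H^n$ of norm at most one.

\begin{proposition}\label{p:fourier}
For all $q,k\ge0$ there is $c>0$ such that for every $\xi\in F^n$
\[
  \limsup_{\delta\to0}\ \sup_{\Upsilon\in\mathcal P_q}\bigl|\E\bigl[\Upsilon(u^\delta)\e^{\im X_\xi(u^\delta)}\bigr]\bigr|\le c\,(1+|\xi|)^{-k}.
\]
If $n=1$, the constant does not depend on $t_1\in[t_0,T]$.
\end{proposition}

By \eqref{e:energy} only large $\xi$ matter. Choose $j$ such that $\lambda=\|\xi_j\|_H$ is largest, and set
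\begin{equation}\label{e:choice}
  t_*=t_j,\qquad\hat\xi=\xi_j/\lambda,\qquad N=32(m+1)+5,\qquad r=\lambda^{-1/N}.
\end{equation}
With $\alpha$ as in \eqref{e:w}, this gives $\lambda\alpha r^4=1/r$. We take $\lambda$ so large that the previous sections apply and that $I$ contains none of the other times $t_i$. From now on $\xi$ and $r$ are fixed while $\delta\to0$, and we write $u$ for $u^\delta$.

\subsection{Localization}

Let $\varphi_r=r^{-3}\varphi(\cdot/r)$.

\begin{lemma}\label{l:centres}
There is $c_0>0$, depending only on $F$ and $D$, such that for small $r$ one can find disjoint balls $B(x_l,3r)\subset D$, $l=1,\dots,L$, with $c_0r^{-3}\le L\le cr^{-3}$ and
\[
  |(\varphi_r*\curl\hat\xi)(x_l)|\ge c_0\qquad\text{for all }l.
\]
\end{lemma}

\begin{proof}
Since $F$ is finite dimensional, \eqref{e:hpF} holds with $D$ replaced by some open set $D'$ with compact closure in $D$. The function $y\mapsto\int_{D'}1\wedge|\curl y|$ is continuous and positive on the unit sphere of $F$. Moreover $\varphi_r*\curl y\to\curl y$ in $L^2(D')$, uniformly on that sphere. Hence $\int_{D'}1\wedge|\varphi_r*\curl\hat\xi|\ge c$ for small $r$. It follows that, for some $c_0>0$, the subset of $D'$ where $|\varphi_r*\curl\hat\xi|\ge c_0$ has measure at least $c_0$. Take for $(x_l)$ a maximal $6r$--separated family in this set, and reduce $c_0$ if necessary.
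\end{proof}

Write $B^l=B(x_l,r)$ and
\[
  |y|_l=r^{1/6}\|y\|_{L^6(I\times B^l)}.
\]
Fix a smooth $\theta:\R\to[0,1]$, equal to $1$ on $(-\infty,3^6]$ and to $0$ on $[4^6,\infty)$. Define
\[
  \psi_l(y)=\theta(|y|_l^6),\qquad
  \Phi_l(y)=\Upsilon(y)\,\e^{\im X_\xi(y)}\,\psi_l(y)\prod_{i<l}\bigl(1-\psi_i(y)\bigr).
\]
If $|u|\le2/r$ a.e. in $I\times B^l$, then $|u|_l^6\le2^8\pi/3<3^6$, and so $\psi_l(u)=1$. Thus $\prod_l(1-\psi_l(u))$ vanishes on the event of Proposition~\ref{p:ball}. By the Cauchy--Schwarz inequality and \eqref{e:energy}, for every $k$ and all $\delta\le r/4$,
\begin{equation}\label{e:partition}
  \Bigl|\E\bigl[\Upsilon(u)\e^{\im X_\xi(u)}\bigr]-\sum_{l=1}^L\E[\Phi_l(u)]\Bigr|\le c_kr^k .
\end{equation}

\subsection{The Girsanov transformation}

Fix $l$. Define the stopping time
\[
  \tau=\inf\bigl\{t\in I:\ |u\uno_{[0,t]}|_l\ge5\bigr\},\qquad\inf\emptyset=\infty,
\]
and let $U=u\,\uno_{(I\cap[0,\tau])\times B^l}$. By Lemma~\ref{l:global} the norm $|u\uno_{[0,t]}|_l$ is continuous in $t$. Hence $\|U\|_{L^6}\le5r^{-1/6}$, with equality if $\tau<\infty$.

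Apply Proposition~\ref{p:pert} to $U$, with $x_0=x_l$ and with $e$ the direction of $(\varphi_r*\curl\hat\xi)(x_l)$. The resulting processes $\rho^a,f^a,g^a$ are progressively measurable and supported in $I\times B^l$. Set $h^a=\cov^+\Pi f^a$. For small $r$,
\[
  \int_I\|h^a\|_K^2\,dt\le1\qquad\text{almost surely, for all }|a|\le2.
\]
Extend the product of $K$ bilinearly to complex vectors, and define
\[
  G_a=\exp\Bigl(-\int_I\scalar{h^a,dW}_K-\frac12\int_I\scalar{h^a,h^a}_K\,dt\Bigr).
\]
Since $h^a$ is a polynomial in $a$, the function $a\mapsto G_a$ is almost surely entire. For $|a|\le2$, the variable $|G_a|^2$ is at most $\e$ times the exponential martingale associated with $-2\operatorname{Re}h^a$. So $\E|G_a|^2\le\e$, and by Cauchy's formula
\begin{equation}\label{e:G}
  \E\Bigl[\sup_{a\in[-1,1]}|\partial_a^kG_a|^2\Bigr]\le c_k .
\end{equation}

Let $a\in[-1,1]$. By Girsanov's theorem, $W^a=W+\int_0^\cdot h^a\,dt$ is a cylindrical Wiener process under $\Prob_a=G_a\Prob$. Let $u^a$ be the solution of \eqref{e:leray} driven by $W^a$, with initial condition $u(0)$. The law of $u^a$ under $\Prob_a$ is the law of $u$ under $\Prob$, hence
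\begin{equation}\label{e:girsanov}
  \E[\Phi_l(u)]=\E[G_a\Phi_l(u^a)].
\end{equation}

\begin{lemma}\label{l:compare}
As $\delta\to0$, uniformly in $a\in[-1,1]$ and $\Upsilon\in\mathcal P_q$,
\[
  \E[\Phi_l(u)]-\E\bigl[G_a\uno_{\{\tau=\infty\}}\Phi_l(u+\rho^a)\bigr]\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $T'=T+1$, $\sigma=\tau\wedge T'$ and $d=u^a-u-\rho^a$. The $\delta$--neighbourhood in space of the support of $\rho^a$ is contained in $B^l$. Therefore, up to time $\tau$, we may replace $U$ by $u$ in \eqref{e:rho}. Since $\cov h^a=\Pi f^a$, the forces cancel in the equation for $d$. On $[0,\sigma]$ we obtain
\begin{equation}\label{e:d}
  \partial_td+\nu Ad=-\Pi\Div\bigl(J(u^a-d)\otimes d+Jd\otimes u^a+g^a\bigr),\qquad d(0)=0 .
\end{equation}
Consider the event
\[
  \Omega_a=\Bigl\{\sup_{[0,T']}\|u^a\|_H+\int_0^{T'}\|u^a\|_V\,dt\le\delta^{-1/4}\Bigr\}.
\]
By \eqref{e:energy}, $\Prob_a[\Omega_a^c]\le c\delta^{1/4}$. When \eqref{e:d} is tested with $d$, the first term on the right gives no contribution. By \eqref{e:J},
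\[
  \frac{d}{dt}\|d\|_H^2\le c\delta^{-3/2}\|u^a\|_V\|d\|_H^2+c\|g^a\|_{L^2_x}^2 .
\]
Gronwall's lemma and Proposition~\ref{p:pert} give, on $\Omega_a$,
\[
  \sup_{[0,\sigma]}\|d\|_H\le c\exp\bigl(c\delta^{-7/4}-\delta^{-15/8}\bigr),
\]
which tends to zero faster than any power of $\delta$. By \eqref{e:J} the same is then true of the norm in $L^6(0,\sigma;V')$ of the right--hand side of \eqref{e:d}. Maximal regularity in Hilbert spaces \cite{DeS} bounds the norm of $d$ in $L^6(0,\sigma;V)$ by a constant times that norm. Since $V\subset L^6$, for small $\delta$ we have
\begin{equation}\label{e:dsmall}
  \sup_{[0,\sigma]}\|d\|_H+\|d\|_{L^6((0,\sigma)\times\dom)}\le\delta\qquad\text{on }\Omega_a .
\end{equation}

On $\Omega_a\cap\{\tau<\infty\}$ we deduce that $|u^a|_l\ge5-|\rho^a|_l-\delta\ge4$, so that $\Phi_l(u^a)=0$. On $\Omega_a\cap\{\tau=\infty\}$ the bound \eqref{e:dsmall} holds on all of $[0,T']$. Each $\psi_i$ is Lipschitz for the norm of $L^6(I\times\dom)$, so on this event
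\[
  |\Phi_l(u^a)-\Phi_l(u+\rho^a)|\le c_\xi\,\delta\,\bigl(1+\sup_{[0,T']}\|u^a\|_H\bigr)^q,
\]
and the $\Prob_a$--expectation of the right--hand side tends to zero.

Finally, $\Phi_l(u^a)$ and $\Phi_l(u+\rho^a)$ are bounded in $L^2(\Prob_a)$, by \eqref{e:energy} and \eqref{e:G}. The contribution of $\Omega_a^c$ thus tends to zero as well, and the lemma follows from \eqref{e:girsanov}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:fourier}}

The perturbation $\rho^a$ vanishes on the balls $B^i$ with $i\ne l$, and at the times $t_i\neq t_*$. Hence
\[
  \psi_i(u+\rho^a)=\psi_i(u)\quad(i\ne l),\qquad
  X_\xi(u+\rho^a)=X_\xi(u)+\lambda\Xi(a),
\]
where $\Xi(a)=\scalar{\rho^a(t_*),\hat\xi}$. Fix $\kappa\in C_c^\infty(-1,1)$ with integral one. Multiply the expression in Lemma~\ref{l:compare} by $\kappa(a)$, integrate in $a$, and use Fubini's theorem. As $\delta\to0$,
\begin{equation}\label{e:osc}
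  |\E[\Phi_l(u)]|\le\E\Bigl[\uno_{\{\tau=\infty\}}\Bigl|\int_{-1}^1\e^{\im\lambda\Xi(a)}\Lambda(a)\,da\Bigr|\Bigr]+o(1),
\end{equation}
where
\[
  \Lambda(a)=\kappa(a)\,G_a\,\psi_l(u+\rho^a)\,\Upsilon(u+\rho^a).
\]

We first examine the phase. By \eqref{e:w}, the choice of $e$ and Lemma~\ref{l:centres},
\[
  \scalar{w(t_*),\hat\xi}=\alpha r^4\,|(\varphi_r*\curl\hat\xi)(x_l)|\ge c_0\alpha r^4 .
\]
By Proposition~\ref{p:pert}, the polynomial $\Xi(a)-a\scalar{w(t_*),\hat\xi}$ is bounded by $c\alpha r^5$ on the disc $|a|\le2$. For small $r$, Cauchy's estimates give on $[-1,1]$
\[
  \Xi'\ge\tfrac12c_0\alpha r^4,\qquad|\Xi^{(j)}|\le c_j\alpha r^5\quad(j\ge2).
\]
Since $\lambda\alpha r^4=1/r$, it follows that
\begin{equation}\label{e:phase}
  \Bigl|\partial_a^j\frac1{\lambda\Xi'(a)}\Bigr|\le c_jr,\qquad a\in[-1,1],\ j\ge0 .
\end{equation}

We turn to the amplitude. On $\{\tau=\infty\}$ we have $|u|_l\le5$. For real $a$,
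\[
  |u+\rho^a|_l^6=r\int_{I\times B^l}\bigl((u+\rho^a)\cdot(u+\rho^a)\bigr)^3 .
\]
The right--hand side is a polynomial in $a$, bounded by a constant on the disc $|a|\le2$. Likewise $\Upsilon(u+\rho^a)$ is a polynomial in $a$, bounded on that disc by $c(1+\sup_{[0,T]}\|u\|_H)^q$. Cauchy's estimates, together with \eqref{e:G} and \eqref{e:energy}, yield
\begin{equation}\label{e:amplitude}
  \E\Bigl[\uno_{\{\tau=\infty\}}\sup_{[-1,1]}|\partial_a^j\Lambda|\Bigr]\le c_j .
\end{equation}

Now integrate by parts $k$ times in \eqref{e:osc}, using the identity $\e^{\im\lambda\Xi}=(\im\lambda\Xi')^{-1}\partial_a\e^{\im\lambda\Xi}$. By \eqref{e:phase} and \eqref{e:amplitude}, $|\E[\Phi_l(u)]|\le c_kr^k+o(1)$. There are at most $cr^{-3}$ values of $l$, and their number does not depend on $\delta$. So \eqref{e:partition} and \eqref{e:choice} give
\[
  \limsup_{\delta\to0}\ \sup_{\Upsilon\in\mathcal P_q}\bigl|\E\bigl[\Upsilon(u)\e^{\im X_\xi(u)}\bigr]\bigr|\le c_kr^{k-3}=c_k\lambda^{-(k-3)/N}.
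\]
Since $N$ is fixed and $k$ is arbitrary, the bound follows. The times entered the constants only through $t_0$, $T$ and the gaps $t_{i+1}-t_i$, which proves the last statement.\qed

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t:main1}]
Let $\mathcal C(\xi)=\E[\e^{\im X_\xi(u)}]$ be the characteristic function of the random variable in the statement. It is smooth, because all moments are finite. For a multi--index $\beta$, the derivative $\partial^\beta\mathcal C(\xi)$ is the limit, along the subsequence that defines $u$, of $\E[\Upsilon(u^\delta)\e^{\im X_\xi(u^\delta)}]$. Here $\Upsilon\in\mathcal P_{|\beta|}$ is a monomial in orthonormal coordinates of $F^n$. By Proposition~\ref{p:fourier}, $\mathcal C\in\mathscr S(F^n)$. The theorem follows by Fourier inversion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main2}]
Let $\mathcal C_t$ be the characteristic function of $\pi_Fu(t)$. For $y\in F$, the process $\scalar{u^\delta,y}$ has drift
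\[
  -\nu\scalar{u^\delta,Ay}+\int_\dom\bigl((Ju^\delta\cdot\nabla)y\bigr)\cdot u^\delta\,dx .
\]
Eigenvectors of $A$ have bounded gradient, so this is a polynomial of degree two on $H$, with bounds independent of $\delta$. Apply It\^o's formula to the function $H_\xi(y)=(\im y)^\beta\e^{\im\scalar{y,\xi}}$ on $F$. For $t_0\le s\le t\le T$,
\begin{multline*}
  \E[H_\xi(\pi_Fu^\delta(t))]-\E[H_\xi(\pi_Fu^\delta(s))]\\
  =c\,(1+|\xi|)^2\int_s^t\E\bigl[\Upsilon(u^\delta(\sigma))\,\e^{\im\scalar{u^\delta(\sigma),\xi}}\bigr]\,d\sigma,
\end{multline*}
where $\Upsilon$ belongs to $\mathcal P_{|\beta|+2}$, with $n=1$, and may depend on $\delta$ and $\xi$. The integrand is bounded uniformly in $\delta$ and $\sigma$, by \eqref{e:energy}. Let $\delta\to0$ along the subsequence that defines $u$. Fatou's lemma and Proposition~\ref{p:fourier} give, for every $k$,
\[
  |\partial^\beta\mathcal C_t(\xi)-\partial^\beta\mathcal C_s(\xi)|\le c_{\beta,k}\,(1+|\xi|)^{-k}\,|t-s|.
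\]
The conclusion follows because the inverse Fourier transform is continuous on $\mathscr S(F)$.
\end{proof}

\begin{remark}\label{r:scope}
The proof uses the fact that the regularization acts at distance at most $\delta$, both in Lemma~\ref{l:eps} and in Proposition~\ref{p:pert}. Spectral Galerkin projections do not have this property. We do not know whether the theorems hold for their limit points, or for arbitrary weak solutions. Similarly, the force $f^a$ has small support, so it cannot be produced by a noise on finitely many Stokes modes. Smoothness of the densities under the sole condition that $\pi_F\cov\cov^\star\pi_F$ is invertible, as in \cite{DebRom}, is not settled by our argument.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BalCar} V.~Bally and L.~Caramellino, \emph{Convergence and regularity of probability laws by using an interpolation method}, Ann. Probab. \textbf{45} (2017), 1110--1159.
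\bibitem{Bis} J.-M.~Bismut, \emph{Martingales, the Malliavin calculus and hypoellipticity under general H\"ormander's conditions}, Z. Wahrsch. Verw. Gebiete \textbf{56} (1981), 469--505.
\bibitem{CKN} L.~Caffarelli, R.~Kohn and L.~Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{35} (1982), 771--831.
\bibitem{ChoVas} K.~Choi and A.~Vasseur, \emph{Estimates on fractional higher derivatives of weak solutions for the Navier--Stokes equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{31} (2014), 899--945.
\bibitem{DapDeb} G.~Da Prato and A.~Debussche, \emph{Ergodicity for the 3D stochastic Navier--Stokes equations}, J. Math. Pures Appl. \textbf{82} (2003), 877--947.
\bibitem{DapZab} G.~Da Prato and J.~Zabczyk, \emph{Stochastic equations in infinite dimensions}, Cambridge University Press, 1992.
\bibitem{DebRom} A.~Debussche and M.~Romito, \emph{Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise}, Probab. Theory Related Fields \textbf{158} (2014), 575--596.
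\bibitem{DeS} L.~de Simon, \emph{Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine}, Rend. Sem. Mat. Univ. Padova \textbf{34} (1964), 205--223.
\bibitem{Fla} F.~Flandoli, \emph{An introduction to 3D stochastic fluid dynamics}, Lecture Notes in Math. 1942, Springer, 2008, 51--150.
\bibitem{FlaGat} F.~Flandoli and D.~G\k{a}tarek, \emph{Martingale and stationary solutions for stochastic Navier--Stokes equations}, Probab. Theory Related Fields \textbf{102} (1995), 367--391.
\bibitem{FlaRom02} F.~Flandoli and M.~Romito, \emph{Partial regularity for the stochastic Navier--Stokes equations}, Trans. Amer. Math. Soc. \textbf{354} (2002), 2207--2241.
\bibitem{FlaRom08} F.~Flandoli and M.~Romito, \emph{Markov selections for the 3D stochastic Navier--Stokes equations}, Probab. Theory Related Fields \textbf{140} (2008), 407--458.
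\bibitem{FouPri} N.~Fournier and J.~Printems, \emph{Absolute continuity for some one--dimensional processes}, Bernoulli \textbf{16} (2010), 343--360.
\bibitem{Gig} Y.~Giga, \emph{Analyticity of the semigroup generated by the Stokes operator in $L_r$ spaces}, Math. Z. \textbf{178} (1981), 297--329.
\bibitem{GigSoh} Y.~Giga and H.~Sohr, \emph{Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier--Stokes equations in exterior domains}, J. Funct. Anal. \textbf{102} (1991), 72--94.
\bibitem{Ler} J.~Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. \textbf{63} (1934), 193--248.
\bibitem{LiuXiaZha} Z.~Liu, S.~Xiang and Z.~Zhang, \emph{Exponential mixing for the stochastic Navier--Stokes equation with localized noise}, arXiv:2608.28964.
\bibitem{MatPar} J.~C.~Mattingly and \'E.~Pardoux, \emph{Malliavin calculus for the stochastic 2D Navier--Stokes equation}, Comm. Pure Appl. Math. \textbf{59} (2006), 1742--1790.
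\bibitem{RomUncond} M.~Romito, \emph{Unconditional existence of densities for the Navier--Stokes equations with noise}, RIMS K\^oky\^uroku \textbf{1905} (2014).
\bibitem{RomTime} M.~Romito, \emph{Time regularity of the densities for the Navier--Stokes equations with noise}, arXiv:1409.1700.
\bibitem{RomHolder} M.~Romito, \emph{H\"older regularity of the densities for the Navier--Stokes equations with noise}, arXiv:1507.02742.
\bibitem{RomSimple} M.~Romito, \emph{A simple method for the existence of a density for stochastic evolutions with rough coefficients}, arXiv:1707.05042.
\bibitem{Sch} V.~Scheffer, \emph{Hausdorff measure and the Navier--Stokes equations}, Comm. Math. Phys. \textbf{55} (1977), 97--112.
\bibitem{Shi} A.~Shirikyan, \emph{Control and mixing for 2D Navier--Stokes equations with space--time localised noise}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 253--280.
\bibitem{SohWah} H.~Sohr and W.~von Wahl, \emph{On the regularity of the pressure of weak solutions of Navier--Stokes equations}, Arch. Math. \textbf{46} (1986), 428--439.
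\bibitem{Tem} R.~Temam, \emph{Navier--Stokes equations and nonlinear functional analysis}, second ed., SIAM, 1995.
\end{thebibliography}
\end{document}
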